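\documentclass[12pt]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\TrPic}{TrPic}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\kk}{\mathrm{k}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}

\begin{document}

\title{Derived Picard groups of zigzag algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the derived Picard group of the zigzag algebra of every finite connected graph without loops. It is generated by the spherical twists along the indecomposable projective modules, the outer automorphisms and the shift. Besides the evident relations there is exactly one more if the graph is Dynkin, and none otherwise. This was known in types $A$ and $D$. We prove an analogous statement for categories generated by a tree of $n$-spherical objects, for every $n\neq1$. The proof passes to $2$-spherical objects by a change of grading and then uses a descent on harmonic heights.
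\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We work over an algebraically closed field $\kk$ of arbitrary characteristic. The standard autoequivalences of the bounded derived category of an algebra $A$ form its derived Picard group $\TrPic(A)$, introduced by Rouquier--Zimmermann \cite{RZ} and Yekutieli \cite{Y}. It is usually much easier to produce elements of this group than to show that they generate it. Complete answers are known, for example, for hereditary algebras \cite{MY} and for self-injective Nakayama algebras \cite{Zv,VZ}.

The zigzag algebra $Z=Z_\Gamma$ of a graph $\Gamma$ is a symmetric algebra whose indecomposable projective modules form a $\Gamma$-configuration of $0$-spherical objects. The twists $T_i$ along them satisfy the relations of the Artin group $B_\Gamma$. If $\Gamma$ is a tree, then $Z$ is derived equivalent to the trivial extension of the path algebra of any orientation of $\Gamma$ \cite{R}. Its derived Picard group was computed by Zvonareva and Volkov in type $A$ \cite{Zv,VZ} and by Nordskova in type $D$ \cite{N}. These computations go through tilting mutations and use that the algebra is representation-finite. Nordskova \cite[Section 1.1]{N} asks what happens in type $E$, for non-Dynkin trees, and for $n$-spherical objects with $n\ne0$.

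In this paper we compute $\TrPic(Z_\Gamma)$ for all graphs, whether Dynkin, affine or wild. For a Dynkin graph let $h$ be the Coxeter number, $\Delta\in B_\Gamma$ the positive lift of the longest element $w_0$, and $\iota\in\Aut\Gamma$ the automorphism induced by $-w_0$.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a finite connected graph without loops and with at least one edge. Multiple edges are allowed. The homomorphism
$$\Phi\colon\big(B_\Gamma\rtimes\Out(Z_\Gamma)\big)\times\langle s\rangle\longrightarrow\TrPic(Z_\Gamma),\qquad \sigma_i\mapsto T_i,\quad s\mapsto[1],$$
where $\langle s\rangle\cong\Z$, is surjective.
\begin{enumerate}
\item If $\Gamma$ is not a Dynkin graph, then $\Phi$ is an isomorphism.
\item If $\Gamma$ is a Dynkin graph, then $\ker\Phi$ is generated by $\Delta\,\iota\,\kappa_{-1}^{\,h-1}s^{1-h}$.
\end{enumerate}
\end{theorem}

Here $\Out(Z_\Gamma)=\{\kappa_\lambda\}_{\lambda\in\kk^*}\times\Aut\Gamma$ whenever $\Gamma$ is a tree (Lemma \ref{lem:out}). In types $E_6$, $E_7$, $E_8$ the additional relation reads $\Delta=\iota\kappa_{-1}s^{11}$, $\Delta=\kappa_{-1}s^{17}$, $\Delta=\kappa_{-1}s^{29}$ respectively. In type $D_m$ with $m\ge5$ we recover the presentation of \cite{N}. For $m=4$ one has $\Aut\Gamma=S_3$, and the generators listed in \cite{N} give a subgroup of index three. That triality has to be added can already be seen on the Grothendieck group.

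Our second result concerns spherical objects of other dimensions.

\begin{theorem}\label{thm:trees}
Let $\Gamma$ be a finite tree with at least one edge and let $n\neq1$ be an integer. Let $\mathcal C$ be an enhanced triangulated category generated by a $\Gamma$-configuration $(S_i)$ of $n$-spherical objects. For every autoequivalence $F$ of $\mathcal C$ there is $g\in B_\Gamma$ such that $gF$ permutes the $S_i$ up to shifts. The element $g$ is unique if $\Gamma$ is not Dynkin. Otherwise it is unique up to left multiplication by a power of $\Delta$.
\end{theorem}

Both theorems are reduced to one statement about $2$-spherical objects, Theorem \ref{thm:smc}. Its part (a) says that $B_\Gamma$ acts transitively on simple-minded collections up to shift, and its part (b) describes the stabiliser. The reduction (Section \ref{sec:gradings}) rests on the fact that rigid complexes admit a second grading. For Dynkin graphs, part (a) is due to Hara--Wemyss \cite{HW}; see also \cite{BDL}, and \cite{IU} for related results in affine type $A$. Faithfulness of the action for Dynkin graphs is due to Brav--Thomas \cite{BT} and, for all $n\ne1$, to Nordskova--Volkov \cite{NV}.

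Outside Dynkin type we use the harmonic heights introduced in the OpenAI preprints \cite{O1,O2} on the $K(\pi,1)$ conjecture and on parabolic subgroups. Three ideas come from there: measuring a coset of a spherical parabolic subgroup by a harmonic extension of a dimension vector, comparing this extension with the convex hull of classes of subobjects, and clearing lower cohomology one layer at a time. Those papers study the orbit of a projective module at an additional framing vertex. In particular \cite{O2} proves faithfulness of the framed action, and Theorem \ref{thm:smc}(b) should be seen as an unframed variant of that result. The new point here is that the descent applies to collections which are not known beforehand to come from a braid (Proposition \ref{prop:key}). This is what gives generation. We prove everything we need from this circle of ideas and do not rely on the results of \cite{O1,O2}.

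\subsection{Possible generalisations}
We make no claim for $n=1$, where spherical objects are not rigid. Graphs with cycles are treated only for the ungraded zigzag algebra and in the setting of Theorem \ref{thm:smc}. For other gradings the main missing step is an analogue of Lemma \ref{lem:degrees}. We also do not treat the symmetric algebras of type $(D_{3m},\frac13,1)$.

\subsection{Notations and conventions}
Modules are right modules and paths are composed from left to right. Triangulated categories and functors between them are $\kk$-linear, and functors are exact. An enhanced category is an idempotent complete triangulated category with a dg enhancement. We write $\Hom^l(X,Y)=\Hom(X,Y[l])$, $\Hom^*=\bigoplus_l\Hom^l$ and $\hom^l=\dim\Hom^l$. A set of objects generates a category if it lies in no proper thick subcategory. The graph $\Gamma$ is always as in Theorem \ref{thm:main}. Its vertex set is $I$, and $a_{ij}$ is the number of edges joining $i$ and $j$. Inequalities between vectors are coordinatewise.

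\section{Preliminaries}

\subsection{Zigzag algebras}
Replace each edge of $\Gamma$ by two opposite arrows $\beta$ and $\bar\beta$.

\begin{definition}[\cite{HK}]
The {\bf zigzag algebra} $Z$ has a basis consisting of the vertex idempotents $e_i$, the arrows, and elements $x_i\in e_iZe_i$. One has $\beta\bar\beta=x_i$ if $\beta$ starts at $i$, and all other products of two non-idempotent basis elements vanish. We put $P_i=e_iZ$.
\end{definition}

The linear form $\tr$ which is $1$ on each $x_i$ and $0$ on the other basis elements makes $Z$ symmetric. The group $\Out(Z)$ acts on $I$, preserving the numbers $a_{ij}$. Since $Z$ is basic, $\Out(Z)\times\langle[1]\rangle$ embeds in $\TrPic(Z)$, and $\Out(Z)$ consists of exactly those standard autoequivalences which fix the isomorphism class of $Z_Z$ \cite{RZ,Y}.

\begin{lemma}\label{lem:out}
If $\Gamma$ is a tree, then $\Out(Z)=\{\kappa_\lambda\}_{\lambda\in\kk^*}\times\Aut\Gamma$. Here $\kappa_\lambda$ multiplies every $x_i$ and one arrow of each opposite pair by $\lambda$.
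\end{lemma}

\begin{proof}
Up to inner automorphisms and $\Aut\Gamma$, an automorphism fixes all $e_i$. It then multiplies each arrow $\beta$ by a scalar $c_\beta$, and $\lambda=c_\beta c_{\bar\beta}$ does not depend on $\beta$. On a tree, two such automorphisms with the same $\lambda$ differ by conjugation with some $\sum d_ie_i$. Inner automorphisms fix the central elements $x_i$, so $\lambda$ is an invariant of the class.
\end{proof}

\subsection{Artin groups}\label{sec:artin}
The {\bf Artin group} $B=B_\Gamma$ has generators $\sigma_i$, $i\in I$. Two distinct generators $\sigma_i,\sigma_j$ commute if $a_{ij}=0$, satisfy $\sigma_i\sigma_j\sigma_i=\sigma_j\sigma_i\sigma_j$ if $a_{ij}=1$, and are subject to no relation otherwise. The Coxeter group $W=\langle s_i\rangle$ has length function $\ell$. It acts by reflections on $\R^I=\bigoplus\R\alpha_i$ with the form $(\alpha_i,\alpha_j)=2\delta_{ij}-a_{ij}$. Recall that $\ell(s_iw)>\ell(w)$ if and only if $w^{-1}\alpha_i\geq0$. Let $\sigma_w\in B$ be the lift of a reduced expression of $w$.

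For $J\subset I$ we have the subgroups $W_J$ and $B_J$, and $B_J$ is the Artin group of the full subgraph on $J$ \cite{vdL}. The set $J$ is {\bf spherical} if $W_J$ is finite. Equivalently, the adjacency matrix of $J$ has spectral radius less than $2$. In this case let $\Delta_J$ be the lift of the longest element. Order a coset $B_Jg$ by setting $u\le v$ if $vu^{-1}$ is a positive word in the $\sigma_j$, $j\in J$. For spherical $J$ this order is a lattice, and the join of $\sigma_iu$ and $\sigma_ju$ is $\Delta_{\{i,j\}}u$ \cite{BS}.

\subsection{Spherical twists}
Consider an enhanced category with finite-dimensional spaces $\Hom^*$. An object $S$ is {\bf $n$-spherical} if $\Hom^*(S,S)\cong\kk[x]/(x^2)$ with $\deg x=n$, and if, for every $X$, composition followed by the coefficient of $x$ is a perfect pairing between $\Hom^*(S,X)$ and $\Hom^*(X,S)$. A {\bf $\Gamma$-configuration} is a family $(S_i)_{i\in I}$ of such objects with $\dim\Hom^*(S_i,S_j)=a_{ij}$ for $i\neq j$. The twist $T_i$ is an autoequivalence, and there are triangles
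$$\Hom^*(S_i,X)\otimes S_i\to X\to T_iX,\qquad T_i^{-1}X\to X\to\Hom^*(X,S_i)^\vee\otimes S_i .$$
The twists satisfy the relations of $B$, so $B$ acts on isomorphism classes of objects \cite{ST,NV}. For the configuration $(P_i)$, the twist $T_i$ is given by the two-sided tilting complex $Ze_i\otimes e_iZ\to Z$, and the relations hold in $\TrPic(Z)$ \cite{RZ,HK}.

\section{Configurations of $2$-spherical objects}\label{sec:two}

In this section and in Sections \ref{sec:descent} and \ref{sec:unique}, $\cD$ is an enhanced category generated by a $\Gamma$-configuration of $2$-spherical objects $S_i$ such that $\Hom^*(S_i,S_j)$ is concentrated in degree $1$ for $i\ne j$. Put $S=\bigoplus S_i$.

The extension closure $\cH$ of the $S_i$ is the heart of a bounded $t$-structure, and the $S_i$ are its simple objects \cite{KN}. We write $H^l$ for the cohomology functors and $\cD^{[a,b]}=\cD^{\ge a}\cap\cD^{\le b}$. Let $\cH_J$ be the extension closure of the $S_j$ with $j\in J$. Identify $K_0(\cD)$ with $\Z^I$ by $[S_i]=\alpha_i$. For $M,N\in\cH$ the space $\Hom^l(M,N)$ vanishes unless $0\le l\le2$, and
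\begin{equation}\label{eq:euler}
([M],[N])=\hom^0(M,N)-\hom^1(M,N)+\hom^2(M,N).
\end{equation}

\begin{definition}
An object $X\in\cD$ is {\bf simple-minded} if
\begin{enumerate}
\item[(i)] $\Hom^l(X,X)=0$ for $l<0$, and $\End(X)\cong\kk\times\dots\times\kk$;
\item[(ii)] $X$ generates $\cD$;
\item[(iii)] $\Hom^*(X',X'')\neq0$ whenever $X\cong X'\oplus X''$ with $X',X''\neq0$.
\end{enumerate}
\end{definition}

The object $S$ is simple-minded, and autoequivalences preserve this property. If $\cD$ is Calabi--Yau, then (iii) follows from (ii), because $\Gamma$ is connected.

\begin{theorem}\label{thm:smc}
\begin{enumerate}
\item[(a)] If $X$ is simple-minded, then $gX\cong S[r]$ for some $g\in B$ and $r\in\Z$.
\item[(b)] Suppose that $gS\cong S[r]$. If $\Gamma$ is Dynkin, then $g=\Delta^{-r}$. Otherwise $g=1$ and $r=0$.
\end{enumerate}
\end{theorem}

We prove (a) in Section \ref{sec:descent} and (b) in Section \ref{sec:unique}. Here we collect three preparatory lemmas. The first two are standard; compare \cite{BT,HW}.

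\begin{lemma}\label{lem:one}
\begin{enumerate}
\item[(a)] $[T_iX]=s_i[X]$, and $[H^lT_iX]-[H^lX]\in\Z\alpha_i$ for all $l$.
\item[(b)] $T_i^{-1}\cD^{\le b}\subset\cD^{\le b}$ and $T_i\cD^{\ge a}\subset\cD^{\ge a}$.
\item[(c)] If $X\in\cD^{\le b}$, then $T_iX\in\cD^{\le b}$ if and only if $\Hom(H^bX,S_i)=0$. If $X\in\cD^{\ge a}$, then $T_i^{-1}X\in\cD^{\ge a}$ if and only if $\Hom(S_i,H^aX)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The defining triangles give (a). They also give $T_i^{\pm1}S_i\cong S_i[\mp1]$ and $T_i^{\pm1}S_j\in\cH$ for $j\ne i$. This implies (b) and $T_i\cD^{\le b}\subset\cD^{\le b+1}$. For $X\in\cD^{\le b}$ the space
$$\Hom(H^{b+1}T_iX,S_j)=\Hom(X,T_i^{-1}S_j[-b-1])$$
is zero if $j\ne i$ and equals $\Hom(H^bX,S_i)$ if $j=i$. The other half of (c) is dual.
\end{proof}

\begin{lemma}\label{lem:red}
\begin{enumerate}
\item[(a)] If $\ell(s_iw)>\ell(w)$, then $\sigma_w^{-1}S_i$ and $\sigma_{w^{-1}}S_i$ lie in $\cH$.
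\item[(b)] Let $J\subset I$ and $w\in W_J$. If $X$ and all $T_jX$, $j\in J$, lie in $\cD^{\le b}$, then so does $\sigma_wX$. If $X$ and all $T_j^{-1}X$, $j\in J$, lie in $\cD^{\ge a}$, then so does $\sigma_w^{-1}X$.
\item[(c)] If $J$ is spherical and $j\in J$, then $\Delta_JS_j\cong S_{\iota(j)}[-1]$, where $\iota$ is the automorphism of $J$ induced by minus the longest element of $W_J$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) and (b) we prove the first assertion by induction on $\ell(w)$. The second is dual.

(a) The case $\ell(w)\le1$ is clear. Suppose next that $w\in W_{\{i,j\}}$. Write $w=w's_p$ with $\ell(w')<\ell(w)$, and let $\{p,q\}=\{i,j\}$. By induction $M=\sigma_{w'}^{-1}S_i$ and $T_qM$ lie in $\cH_{\{i,j\}}$. So $\Hom(M,S_q)=0$, and $M$ surjects onto $S_p$. If $S_p$ embedded in $M$, then $\End(M)=\kk$ would force $M\cong S_p$. This would give $w^{-1}\alpha_i=-\alpha_p$, a contradiction. Hence $T_p^{-1}M\in\cH$.

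In general, choose $j$ with $\ell(s_jw)<\ell(w)$. Write $w=uv$ with $u\in W_{\{i,j\}}$ and $v$ shortest in $W_{\{i,j\}}w$. Then $\sigma_u^{-1}S_i\in\cH_{\{i,j\}}$, and $\sigma_v^{-1}$ sends $S_i$ and $S_j$ into $\cH$ by induction.

(b) Let $\sigma_wX\in\cD^{\le b}$ and $\ell(s_jw)>\ell(w)$ with $j\in J$. Then $\sigma_w^{-1}S_j\in\cH_J$. Therefore $\Hom(H^b\sigma_wX,S_j)=\Hom(H^bX,\sigma_w^{-1}S_j)=0$, and Lemma \ref{lem:one}(c) applies.

(c) Write the longest element as $ws_j$. Then $\Delta_JS_j\cong\sigma_wS_j[-1]$, and $\sigma_wS_j$ is an object of $\cH$ of class $\alpha_{\iota(j)}$.
\end{proof}

\begin{lemma}\label{lem:ext}
Let $X\in\cD^{\le b}$ be simple-minded. Then $\Hom^1(H^bX,H^lX)=0$ for all $l<b$. If $X\in\cH[-b]$, then $X\cong S[-b]$.
\end{lemma}

\begin{proof}
We may assume $b=0$. Put $M=H^0X$ and $Y=X[l+1]$, and let $f\colon M\to(H^lX)[1]=(H^{-1}Y)[1]$. Since $\Hom^{\ge3}$ vanishes on $\cH$, the map $f$ lifts to $M\to\tau_{\le-1}Y$. The composite
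$$X\to M\to\tau_{\le-1}Y\to Y$$
is zero by (i): it has negative degree if $l<-1$, and its square is zero if $l=-1$. So $M\to Y$ factors through $(\tau_{<0}X)[1]\in\cD^{\le-2}$, and its composite with $Y\to\tau_{\ge-1}Y$ vanishes. This composite is $f$ followed by $(H^{-1}Y)[1]\to\tau_{\ge-1}Y$. Hence $f$ factors through $(\tau_{\ge0}Y)[-1]\in\cD^{\ge1}$, and $f=0$.

Let $X\in\cH$. By (i), the extension closure of its indecomposable summands is an exact abelian subcategory whose simple objects are these summands \cite{Ri}. The objects with cohomology in this subcategory form a thick subcategory of $\cD$. By (ii) the extension closure is therefore all of $\cH$.
\end{proof}

\section{The two gradings of $Z$}\label{sec:gradings}

Assign integers $d(\beta)$ to the arrows so that $d(\beta)+d(\bar\beta)=n$ for all $\beta$. This makes $Z$ a dg algebra with zero differential. In its perfect derived category $\cD_d$ the $P_i$ form a $\Gamma$-configuration of $n$-spherical objects. Thus $\cD_0=\mathrm K^b(\mathrm{proj}\,Z)$. For the grading $p$ by path length, $\cD_p$ is a category as in Section \ref{sec:two}. In this section we assume:
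\begin{equation}\label{eq:H}
\text{$d=0$, or $\Gamma$ is a tree, $n\ne1$, and each $d(\beta)$ is $\lfloor n/2\rfloor$ or $\lceil n/2\rceil$.}
\end{equation}
Then every object of $\cD_d$ is an iterated extension of shifts of the $P_i$. For $n\ge2$ this holds because the $P_i$ are the simple objects of a bounded heart \cite{KN}. For $n\le0$ it holds because $Z$ is a silting object \cite[Section 2]{AI}.

\subsection{Lifting rigid objects}
Give $Z$ the bigrading $(d,p)$. Consider the derived category $\widehat\cG$ of bigraded modules with a $Z$-linear differential of bidegree $(1,1)$. Its suspension $[1]$ shifts both degrees, and we write $\{1\}$ for the shift of the second degree alone. By \eqref{eq:H} the automorphism $z\mapsto(-1)^{d(z)}z$ is inner, so the sign of the differential does not affect the isomorphism class of a module.

The subcategory $\cG\subset\widehat\cG$ of compact objects is generated by the $P_i\{j\}$. Forgetting the second or the first degree gives conservative functors $U$ and $V$, with $U\cG\subset\cD_d$ and $V\cG\subset\cD_p$. For $X\in\cG$ and $Y\in\widehat\cG$ we have
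\begin{equation}\label{eq:hom}
\Hom^l(UX,UY)=\bigoplus_j\Hom(X,Y[l]\{j\}),\qquad
\Hom^r(VX,VY)=\bigoplus_{l+j=r}\Hom(X,Y[l]\{j\}),
\end{equation}
as one checks on the generators. We use three further facts.
\begin{enumerate}
\item[(G1)] The maps defining $T_i^{\pm1}$ are bihomogeneous. So every word in the $\sigma_i^{\pm1}$ acts on $\cG$, compatibly with $U$ and $V$.
\item[(G2)] If $X\in\cG$ and $UX$ or $VX$ is a shift of $P_i$, then $X\cong P_i[l]\{j\}$ for some $l,j$. Indeed, $P_i$ has a local endomorphism ring, so some homogeneous component of an isomorphism is an isomorphism.
\item[(G3)] For $X,Y\in\cG$ we have $\hom^r(VX,VY)=\hom^{2-r}(VY,VX)$. This is Serre duality in $\cG$, since $\tr$ identifies $Z$ with its dual up to a shift of bidegree by $(n,2)$.
\end{enumerate}

The gradability of rigid objects is a well-known principle. We include the usual argument.

\begin{lemma}\label{lem:lift}
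If $E\in\cD_d$ is indecomposable and $\Hom^1(E,E)=0$, then $E\cong U\widetilde E$ for some $\widetilde E\in\cG$.
\end{lemma}

\begin{proof}
Represent $E$ by a homotopy projective dg module $(M,\delta)$, where $M$ is a finite sum of shifts of the $P_i$. Let $G$ be the automorphism group of the graded module $M$. The grading $p-d$ defines an action of $\mathbb G_m$ on each $P_i$, hence on $M$, and this action normalises $G$. So $G\rtimes\mathbb G_m$ acts by conjugation on the variety of differentials on $M$.

The tangent space to this variety at $\delta$ consists of $1$-cocycles of the endomorphism complex. The tangent space to $G\delta$ contains all $1$-coboundaries. Since $\Hom^1(E,E)=0$, the orbits of $\delta$ under $G$ and $G\rtimes\mathbb G_m$ have the same dimension. Hence the stabiliser of $\delta$ surjects onto $\mathbb G_m$, and so does its maximal torus. Choose a one-parameter subgroup of the stabiliser lying over $t\mapsto t^N$ with $N\ne0$.

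Its weights, divided by $N$, give a $\mathbb Q$-grading of $M$ which is compatible with the grading $p-d$ of $Z$ and is preserved by $\delta$. Grouping the degrees modulo $\Z$ decomposes $(M,\delta)$ into a direct sum, and only one summand is not contractible. Translate its degrees into $\Z$ and add the cohomological degree to them. This gives the second grading of a module $\widetilde E$. It is finite-dimensional and homotopy projective, hence compact.
\end{proof}

\begin{lemma}\label{lem:degrees}
Let $F$ be an autoequivalence of $\cD_d$. There are objects $E_i\in\cG$ such that $UE_i\cong FP_i$ and $\bigoplus VE_i$ is simple-minded in $\cD_p$.
\end{lemma}

\begin{proof}
Since $n\ne1$, Lemma \ref{lem:lift} provides lifts $E_i$. Put $E=\bigoplus E_i$. By \eqref{eq:hom}, no non-zero object of $\widehat\cG$ is right orthogonal to all $E[l]\{j\}$. So the $E\{j\}$ generate $\cG$ \cite[Section 5.3]{K}, and $VE$ generates $\cD_p$.

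By \eqref{eq:hom} we have $\Hom^*(VE,VE)=\Hom^*(UE,UE)\cong Z$. The left-hand side defines a new grading $p'$ on $Z$. The $e_i$ have degree $0$, and the $x_i$ have degree $2$ by (G3). If $\Gamma$ has multiple edges, choose homogeneous bases of $e_iZe_j$ and $e_jZe_i$ which are dual with respect to $\tr$, and use them as the arrows. In every case the arrows are now homogeneous, and
$$p'(\beta)=1+\theta(\beta),\qquad\theta(\bar\beta)=-\theta(\beta).$$
Suppose that $\theta$ sums to zero along every cycle of $\Gamma$. Replacing each $E_i$ by a suitable $E_i\{j_i\}$ then gives $\theta=0$. So $\hom^l(VE_i,VE_j)=\hom^l_{\cD_p}(P_i,P_j)$ for all $i,j,l$, and $VE$ is simple-minded. This settles the case of a tree.

Now let $c$ be an oriented cycle of length $r$ which uses no edge twice. We must show that $\theta(c)=0$. Here $d=0$, so $\widehat\cG$ is the derived category of graded $(Z,p)$-modules.

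Since $\Gamma$ is not Dynkin, $(Z,p)$ is Koszul \cite{MV}. We recall the reason. By induction, the $m$-th syzygy of the simple module at $i$ lives in degrees $m$ and $m+1$, with dimension vectors $v_m$ and $v_{m-1}$. Here $v_{-1}=0$, $v_0=\alpha_i$ and $v_{m+1}=(a_{ij})v_m-v_{m-1}$. Pairing with a positive eigenvector of $(a_{ij})$, whose eigenvalue is at least $2$, shows that $v_m\ne0$. The syzygy is indecomposable, so it is generated in degree $m$, and the induction continues.

Koszulity and d\'evissage give the following property. If $M,N\in\widehat\cG$ have finite-dimensional total cohomology, then
\begin{equation}\label{eq:bounded}
\{\,l+j\mid\Hom(M,N[l]\{j\})\ne0\,\}\quad\text{is a finite set.}
\end{equation}
The $E_i\{j\}$ are compact generators with no morphisms of non-zero cohomological degree between them. By \cite[Section 9.2]{K} they identify $\widehat\cG$ with the derived category of graded $(Z,p')$-modules. The simple $(Z,p')$-modules correspond to objects with finite-dimensional total cohomology, compatibly with $\{1\}$. So they satisfy \eqref{eq:bounded}.

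The Yoneda algebra of $Z$ is its quadratic dual. It is generated by classes $\beta^*$ dual to the arrows, with one relation $\sum\beta^*\bar\beta^*=0$ at each vertex. Killing all arrows outside $c$ maps it onto the path algebra of an oriented cycle. Thus the product of the $\beta^*$ taken $m$ times around $c$ is non-zero. For the grading $p'$ this class has $l=mr$ and $j=-m(r+\theta(c))$. So $l+j=-m\theta(c)$, and \eqref{eq:bounded} forces $\theta(c)=0$.
\end{proof}

\subsection{A relation in $\TrPic(Z)$}

\begin{lemma}\label{lem:rel}
If $\Gamma$ is Dynkin, then $\Delta$ acts as $\iota\,\kappa_{-1}^{\,h-1}[h-1]\in\TrPic(Z)$.
\end{lemma}

\begin{proof}
Take $d=0$. By Lemma \ref{lem:red}(c) and (G2) we have $\Delta P_i\cong P_{\iota(i)}[l_i]\{-l_i-1\}$ in $\cG$. All $l_i$ equal one number $l$, because $\Hom^*_{\cD_0}(P_i,P_j)$ is non-zero and concentrated in degree $0$ for adjacent $i,j$.

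The group $K_0(\cG)$ is a free $\Z[q^{\pm1}]$-module on the $[P_i]$, with $q$ acting as $\{-1\}$. The twist $T_i$ changes every class by a multiple of $[P_i]$ and sends $[P_i]$ to $-q^2[P_i]$. So its determinant is $-q^2$. As $\Delta$ has length $|I|h/2$, comparing determinants gives $l+1=h$. By Lemma \ref{lem:out}, $\Delta$ acts as $\iota\kappa_\lambda[h-1]$ for some $\lambda$.

For an endomorphism $f$ of a bounded complex $X$ of projectives put $\Tr f=\sum_m(-1)^m\tr f^m$, where $\tr$ is summed over the diagonal entries of a matrix. This trace is well defined on $\cD_0$. The terms of $T_iX$ are those of $X\oplus(Xe_i\otimes P_i)[1]$, and $T_if$ acts on the second summand by matrices with entries in $\kk e_i$. Since $\tr e_i=0$, we get $\Tr T_if=\Tr f$. The functors $\iota$, $\kappa_\lambda$ and $[1]$ multiply $\Tr$ by $1$, $\lambda$ and $-1$ respectively. Hence $\lambda=(-1)^{h-1}$.
\end{proof}

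\section{Main result}\label{sec:main}

We now deduce Theorems \ref{thm:main} and \ref{thm:trees} from Theorem \ref{thm:smc}.

\begin{proposition}\label{prop:transfer}
Assume \eqref{eq:H}.
\begin{enumerate}
\item[(a)] For every autoequivalence $F$ of $\cD_d$ there is $g\in B$ such that $gF$ permutes the $P_i$ up to shifts.
\item[(b)] If $g\in B$ permutes the $P_i\in\cD_d$ up to shifts, then $g=1$, or $\Gamma$ is Dynkin and $g$ is a power of $\Delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Take the $E_i$ from Lemma \ref{lem:degrees}. By Theorem \ref{thm:smc}(a) and (G1), there are $g$, $r$ and a permutation $\pi$ with $V(gE_i)\cong P_{\pi(i)}[r]$. By (G2), $gFP_i\cong U(gE_i)$ is a shift of $P_{\pi(i)}$.

(b) By (G1) and (G2) we have $gP_i\cong P_{\pi(i)}[r_i]$ in $\cD_p$. Morphisms between adjacent objects of the configuration have degree $1$, so all $r_i$ are equal. Now apply Theorem \ref{thm:smc}(b).
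\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The shift is central. The bimodule description of the twists gives $\varphi T_i\varphi^{-1}=T_{\varphi(i)}$ for $\varphi\in\Out(Z)$. So $\Phi$ is a homomorphism.

Suppose that $g\varphi s^r\in\ker\Phi$. Then $g$ permutes the $P_i$ up to shifts. If $\Gamma$ is not Dynkin, then $g=1$ by Proposition \ref{prop:transfer}(b). If $\Gamma$ is Dynkin, then $g$ is a power of $\Delta$. We may then assume $g=1$ after multiplying by a power of $\Delta\iota\kappa_{-1}^{h-1}s^{1-h}$, which lies in the kernel by Lemma \ref{lem:rel}. Since $\Phi$ is injective on $\Out(Z)\times\langle s\rangle$, the kernel is as claimed.

Finally, let $F\in\TrPic(Z)$. It restricts to $\cD_0$, so $gFP_i\cong P_{\pi(i)}[l_i]$ for some $g\in B$ and some permutation $\pi$. As before, all $l_i$ equal one number $l$. Then $gF[-l]$ fixes $Z_Z$ and so belongs to $\Out(Z)$. Thus $\Phi$ is surjective.
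\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trees}]
Shift the $S_i$ so that the morphisms between adjacent objects have degrees $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$. If $n=2$, we apply Theorem \ref{thm:smc} directly, with $X=FS$. For uniqueness, note as above that the shifts must all be equal.

Let $n\ne1,2$. Choose generators $\beta,\bar\beta$ of the morphism spaces along each edge. By sphericity, $\beta\bar\beta$ is a non-zero nilpotent endomorphism. Rescaling outwards from a root of the tree identifies $\Hom^*(S,S)$ with $(Z,d)$, where $d$ satisfies \eqref{eq:H}. Since $\Gamma$ is a tree, there are numbers $t_i$ with $d(z)=\frac n2p(z)+t_j-t_i$ for all basis elements $z\in e_iZe_j$.

Consider a strictly unital minimal $A_\infty$-model of the dg endomorphism category of the $S_i$. Suppose that a basis element $z$ occurs in $m_r(z_1,\dots,z_r)$ with $r\ge3$. Then all $p(z_q)\ge1$, and
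$$r-2=\tfrac n2\Big(\sum_qp(z_q)-p(z)\Big),\qquad\sum_qp(z_q)-p(z)\ge r-2>0.$$
This forces $0<n\le2$, which we have excluded. So the model is formal and $\mathcal C\simeq\cD_d$, with $S_i$ corresponding to $P_i$. The theorem follows from Proposition \ref{prop:transfer}.
\end{proof}

\section{Harmonic descent}\label{sec:descent}

In this section we prove Theorem \ref{thm:smc}(a). The aim is to shrink the top cohomology of $X$ without lowering its bottom degree.

\subsection{Harmonic extension}
Let $J$ be spherical and $x\in\R^I$. There is a unique vector $\eta_J(x)$ which agrees with $x$ outside $J$ and is orthogonal to all $\alpha_j$, $j\in J$. Following \cite{O1}, we call it the {\bf harmonic extension}. Write $|x|$ for the sum of the coordinates of $x$. Call $x$ {\bf antidominant} if $(x,\alpha_i)\le0$ for all $i\in I$.

\begin{lemma}\label{lem:harm}
Let $x\in\Z_{\ge0}^I$, $\eta=\eta_J(x)$, $y=x-\eta$ and $D=\{i\mid(\eta,\alpha_i)>0\}$.
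\begin{enumerate}
\item[(a)] $\eta\ge0$, and the denominators of its coordinates are bounded in terms of $\Gamma$.
\item[(b)] The set $J\cup D$ is spherical. Let $J'\supsetneq J$ be spherical. Then $|\eta_{J'}(x)|<|\eta|$ if $J'\subset J\cup D$, and $|\eta_{J'}(x)|\ge|\eta|$ if $J'\cap D=\varnothing$.
\item[(c)] If $J'\subset J$, then $\eta_{J'}(x)=\eta+\sum_{j\in J\setminus J'}y_j\,\eta_{J'}(\alpha_j)$, and $|\eta_{J'}(\alpha_j)|>0$ for these $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C_J$ be the Cartan matrix of $J$. Expanding $C_J^{-1}$ as a geometric series in the adjacency matrix shows that its entries are non-negative. The $J$-part of $\eta$ is $C_J^{-1}\big(\sum_{i\notin J}a_{ji}x_i\big)_{j\in J}$, which gives (a). Part (c) follows from (a) and linearity.

Let $J''$ be a connected component of $J\cup D$ which meets $D$. As $\eta\ge0$, the vector $C_{J''}(\eta|_{J''})$ is at least $((\eta,\alpha_j))_{j\in J''}$. So it is non-negative and non-zero. Pairing it with a positive eigenvector of the adjacency matrix of $J''$ shows that the spectral radius is less than $2$. The other components lie in $J$, so $J\cup D$ is spherical. The inequalities follow from $\eta_{J'}(x)=\eta-C_{J'}^{-1}\big((\eta,\alpha_j)\big)_{j\in J'}$.
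\end{proof}

Fix $b\in\Z$ and a spherical set $J$. For $X\in\cD^{\le b}$ put
$$\eta=\eta_J([H^bX]),\qquad y(X)=[H^bX]-\eta\in\R^J.$$
By Lemma \ref{lem:one}(a), $\eta$ is the same for all objects of $B_JX\cap\cD^{\le b}$. A {\bf $J$-quotient} of $M\in\cH$ is a quotient of $M$ by a subobject lying in $\cH_J$. For a linear form $\gamma$ on $\R^J$ set
$$\phi_X(\gamma)=\max\{\gamma([Q]-\eta)\mid Q\text{ is a $J$-quotient of }H^bX\}.$$
This is a maximum of finitely many linear functions, so it is convex and continuous. A form $\lambda$ is {\bf dominant} if $\lambda(\alpha_j)\ge0$ for all $j\in J$. The $W_J$-translates of the dominant cone are called chambers. They cover $(\R^J)^*$.

\begin{lemma}\label{lem:phi}
\begin{enumerate}
\item[(a)] If $\lambda$ is dominant and $w\in W_J$, then $\phi_X(w\lambda)=\lambda(y(\sigma_w^{-1}X))$.
\item[(b)] If $j\in J$, $T_jX\in\cD^{\le b}$ and $\gamma(\alpha_j)\le0$, then $\phi_X(s_j\gamma)\le\phi_X(\gamma)$.
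\end{enumerate}
\end{lemma}

\begin{proof}
Put $M=H^bX$, and note that $W_J$ fixes $\eta$.

(a) For $w=1$ the maximum is attained at $Q=M$. If $\ell(s_jw)<\ell(w)$, then $(w\lambda)(\alpha_j)\le0$. So by induction it suffices to show that
$$\phi_X(\gamma)=\phi_{T_j^{-1}X}(s_j\gamma)\qquad\text{whenever }\gamma(\alpha_j)\le0.$$
The functor $H^0T_j^{-1}$ is right exact on $\cH$ and kills $S_j$. Let $\overline M$ be the quotient of $M$ by its largest subobject in $\cH_{\{j\}}$. By Lemma \ref{lem:one}, $M':=H^bT_j^{-1}X$ is isomorphic to $T_j^{-1}\overline M$.

As $\gamma(\alpha_j)\le0$, the maximum on the left is attained at some $Q$ with $\Hom(S_j,Q)=0$. Then $T_j^{-1}Q$ is a $J$-quotient of $M'$ of class $s_j[Q]$. This gives the inequality $\le$.

As $(s_j\gamma)(\alpha_j)\ge0$, the maximum on the right is attained at some $Q'=M'/A'$ with $\Hom(A',S_j)=0$. Neither $M'$ nor $Q'$ has a quotient $S_j$. So $T_j$ takes $0\to A'\to M'\to Q'\to0$ to an exact sequence in $\cH$. Thus $T_jQ'$ is a $J$-quotient of $\overline M$, and hence of $M$. This gives the inequality $\ge$.

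(b) Let $Q$ attain $\phi_X(s_j\gamma)$ and put $r=\hom^0(S_j,Q)$. Since $\Hom(M,S_j)=0$, we have $\hom^2(S_j,Q)=\hom^0(Q,S_j)=0$. So $(\alpha_j,[Q])\le r$ by \eqref{eq:euler}, and
$$\phi_X(s_j\gamma)=\gamma([Q]-\eta)-(\alpha_j,[Q])\,\gamma(\alpha_j)\le\gamma([Q/S_j^{\,r}]-\eta)\le\phi_X(\gamma).\qedhere$$
\end{proof}

\subsection{The descent}
If $\eta$ is not antidominant, we can decrease $|\eta|$ by enlarging $J$. The next proposition deals with the remaining case.

\begin{proposition}\label{prop:key}
Let $X\in\cD^{[a,b]}$ be simple-minded, let $J$ be spherical, and suppose that $\eta=\eta_J([H^bX])$ is antidominant. Then there is $Y\in B_JX\cap\cD^{[a,b]}$ such that $y(Y)$ has a negative coordinate, or $H^bY=0$, or $Y\cong S[-b]$.
\end{proposition}

\begin{proof}
Put $\mathcal O=B_JX\cap\cD^{[a,b]}$ and use induction on $|J|$. If $y_j(Y)=0$ for some $Y\in\mathcal O$ and $j\in J$, then $\eta_{J\setminus\{j\}}([H^bY])=\eta$, and we apply the induction hypothesis to $Y$. So we may assume that
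\begin{equation}\label{eq:pos}
y_j(Y)>0\qquad\text{for all }Y\in\mathcal O,\ j\in J.
\end{equation}
Call $N$ {\bf orthogonal} if $\Hom^*(S_j,N)=0$ for all $j\in J$. Such objects are fixed by $B_J$. Let $c\in[a,b]$ be the largest integer for which some $Y\in\mathcal O$ has $H^lY$ orthogonal for all $l<c$. Fix such a $Y$. In the first three steps we assume $c<b$ and derive a contradiction.

\smallskip
{\it Step 1. We may assume that $\Hom(S_j,H^cY)=0$ for all $j\in J$.}
As in \cite{HW}, we use a maximal element. Choose $w\in W_J$ of maximal length with $Y_1=\sigma_wY\in\cD^{\le b}$. The functor $\sigma_w$ fixes $\tau_{<c}Y$ and preserves $\cD^{\ge c}$. So $Y_1\in\mathcal O$, and
$$\tau_{<c}Y_1\cong\tau_{<c}Y,\qquad\tau_{\ge c}Y_1\cong\sigma_w\tau_{\ge c}Y.$$
Let $j\in J$. If $\ell(s_jw)<\ell(w)$, then $T_j^{-1}\tau_{\ge c}Y_1\in\cD^{\ge c}$, so $\Hom(S_j,H^cY_1)=0$.

If $\ell(s_jw)>\ell(w)$, then $T_jY_1\notin\cD^{\le b}$, so $H^bY_1$ surjects onto $S_j$. An embedding $S_j\to H^cY_1$ would lift to $S_j[-c]\to Y_1$, because $\tau_{<c}Y_1$ is orthogonal. The composite $Y_1\to S_j[-b]\to Y_1[c-b]$ would then be non-zero on $H^b$, contradicting (i). We replace $Y$ by $Y_1$.

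\smallskip
{\it Step 2. We have $\phi_Y(\gamma)>0$ for all $\gamma\neq0$.}
By Step 1 and Lemmas \ref{lem:one}(c) and \ref{lem:red}(b), $\sigma_w^{-1}\tau_{\ge c}Y\in\cD^{\ge c}$ for all $w\in W_J$. Hence $\sigma_w^{-1}Y\in\mathcal O$. The claim follows from Lemma \ref{lem:phi}(a) and \eqref{eq:pos}.

\smallskip
{\it Step 3. The object $N=H^cY$ is orthogonal.}
Put $M=H^bY$ and $y=y(Y)$, and let $A\subset M$ lie in $\cH_J$. By Step 1, $\Hom(A,N)=0$. The map $\Hom^2(M,N)\to\Hom^2(A,N)$ is onto, because $\Hom^3$ vanishes on $\cH$. Also $\Hom^1(M,N)=0$ by Lemma \ref{lem:ext}, and $(\eta,[N])\le0$ by antidominance. Together with \eqref{eq:euler}, these four facts give
\begin{equation}\label{eq:chain}
([A],[N])\le\hom^2(A,N)\le\hom^2(M,N)\le([M],[N])\le(y,[N]).
\end{equation}
Let $\gamma$ be the restriction of $-(\,\cdot\,,[N])$ to $\R^J$. By \eqref{eq:chain}, $\gamma(y-[A])\le0$ for all such $A$. This means $\phi_Y(\gamma)\le0$, so $\gamma=0$ by Step 2.

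Both ends of \eqref{eq:chain} therefore vanish. Hence $\Hom^2(A,N)=0$, and then $\Hom^*(A,N)=0$ by \eqref{eq:euler}. As this holds for all such $A$, we get $\Hom^*(S_j,N)=0$ for every composition factor $S_j$ of any of them. Every $j\in J$ occurs in this way. Otherwise $\phi_Y$ would take the value $-y_j<0$ on minus the $j$-th coordinate form. So $N$ is orthogonal, which contradicts the choice of $c$.

\smallskip
{\it Step 4.} We now know that $c=b$. Let $M=H^bY$ and $N=H^lY$ with $l<b$. As $N$ is orthogonal, $(y(Y),[N])=0$. By Lemma \ref{lem:ext},
$$\hom^0(M,N)+\hom^2(M,N)=([M],[N])=(\eta,[N])\le0.$$
Thus $\Hom^*(M,\tau_{<b}Y)=0$, and $Y\cong M[-b]\oplus\tau_{<b}Y$. By (iii) one of the summands vanishes. So $H^bY=0$, or $Y\cong S[-b]$ by Lemma \ref{lem:ext}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smc}(a)]
Fix $a$ with $X\in\cD^{\ge a}$, and let $b$ be minimal with $BX\cap\cD^{[a,b]}\ne\varnothing$. By Lemma \ref{lem:harm}(a) we can choose $X'$ in this set and a spherical $J$ for which $|\eta_J([H^bX'])|$ is minimal. By Lemma \ref{lem:harm}(b), this harmonic extension is antidominant. Apply Proposition \ref{prop:key} to $X'$. If $y_j(Y)<0$, then the pair $(Y,J\setminus\{j\})$ contradicts minimality, by Lemma \ref{lem:harm}(c). The equality $H^bY=0$ contradicts the choice of $b$. Hence $Y\cong S[-b]$.
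\end{proof}

\section{Braids which fix the configuration}\label{sec:unique}

It remains to prove Theorem \ref{thm:smc}(b). Put
$$R_b=\{g\in B\mid gS\in\cD^{\le b}\}.$$
We regard $R_b$ as a full subgraph of the Cayley graph in which $g$ is joined to each $\sigma_ig$. Let $B^-$ be the monoid generated by the $\sigma_i^{-1}$, so that $B^-R_b\subset R_b$. When $b$ and $J$ are fixed, we write $y(g)$ and $\phi_g$ for $y(gS)$ and $\phi_{gS}$.

\subsection{Spherical cosets}
Let $J$ be spherical and let $K$ be a coset $B_Jg$.

\begin{lemma}\label{lem:dir}
Any two elements of $K\cap R_b$ have a common lower bound and a common upper bound in $K\cap R_b$. In particular, they are joined by a path in $K\cap R_b$.
\end{lemma}

\begin{proof}
Choose a common lower bound and a common upper bound $z$ in the lattice $K$. The lower bound lies in $R_b$. On the set $\{u\in K\cap R_b\mid u\le z\}$ consider the moves $u\mapsto\sigma_ju$, $j\in J$. Every sequence of moves terminates. If $\sigma_iu$ and $\sigma_ju$ lie in this set, so does their join $\Delta_{\{i,j\}}u$, by Lemma \ref{lem:red}(b). By Newman's lemma, all maximal sequences of moves starting from the lower bound end at the same element. This element is the required upper bound.
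\end{proof}

Call $g\in K\cap R_b$ {\bf low} if $y(g)$ has a negative coordinate. For $i\in J$, call two elements $g,\sigma_ig\in K\cap R_b$ {\bf linked} if $y_j(g)<0$ for some $j\neq i$. Both are then low, since $y_j(\sigma_ig)=y_j(g)$.

\begin{lemma}\label{lem:low}
Any two low elements are connected by a chain of linked elements.
\end{lemma}

\begin{proof}
For $g\in K\cap R_b$ let $L(g)$ be the set of low elements of the form $\sigma_w^{-1}g$ with $w\in W_J$. By Lemma \ref{lem:phi}(a), $\sigma_w^{-1}g$ is low exactly when the chamber of $w$ meets the open convex set $\{\phi_g<0\}$. Join two such chambers by a generic segment inside this set. It passes from the chamber of $w$ to that of $ws_i$ at a point $w\lambda$, where $\lambda$ is dominant, $\lambda(\alpha_i)=0$ and $\lambda(y(\sigma_w^{-1}g))<0$. So $\sigma_w^{-1}g$ and $\sigma_{ws_i}^{-1}g$ are linked. Thus $L(g)$ is connected by links.

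Suppose that $L(g)\ne\varnothing$ and $\sigma_ig\in R_b$ with $i\in J$. By Lemma \ref{lem:phi}(b), the set $\{\phi_g<0\}$ contains an interior point $\gamma$ of a chamber with $\gamma(\alpha_i)>0$. If this is the chamber of $w$, then $\ell(s_iw)>\ell(w)$. Hence
$$\sigma_w^{-1}g=\sigma_{s_iw}^{-1}\sigma_ig\in L(g)\cap L(\sigma_ig).$$
A low element $g$ belongs to $L(g)$. It is therefore connected by links to $L(z)$ for every $z\ge g$ in $K\cap R_b$. Now apply Lemma \ref{lem:dir}.
\end{proof}

\subsection{The components of $R_b$}

\begin{lemma}\label{lem:top}
If $g_0S\cong S[-b]$, then the component of $R_b$ containing $g_0$ is $B^-g_0$. If $\Gamma$ is not Dynkin, this component does not meet $R_{b-1}$.
\end{lemma}

\begin{proof}
Define the depth of $g\in B^-g_0$ to be minus the exponent sum of $gg_0^{-1}$. We show by induction on the depth that $g\in B^-g_0$ and $\sigma_ig\in R_b$ imply $\sigma_ig\in B^-g_0$. For $g=g_0$ there is no such $i$, by Lemma \ref{lem:one}(c).

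Otherwise $\sigma_jg\in B^-g_0$ for some $j$, and we may assume $j\ne i$. By Lemma \ref{lem:red}(b), $\sigma_wg\in R_b$ for all $w\in W_{\{i,j\}}$. By induction, $\sigma_wg\in B^-g_0$ whenever $w$ has a reduced expression ending in $s_j$. Depths are non-negative, so $W_{\{i,j\}}$ is finite and $\Delta_{\{i,j\}}g\in B^-g_0$. Since $\sigma_ig\in B^-\Delta_{\{i,j\}}g$, the first assertion follows.

If $g\in B^-g_0$ lies in $R_{b-1}$, then $\sigma_wg\in R_b$ for all $w\in W$, again by Lemma \ref{lem:red}(b). All these elements then lie in $B^-g_0$. So $\ell$ is bounded on $W$, and $\Gamma$ is Dynkin.
\end{proof}

\begin{proposition}\label{prop:morse}
Let $R$ be a component of $R_b$ containing no $g$ with $gS\cong S[-b]$. Then $R\cap R_{b-1}$ is connected.
\end{proposition}

\begin{proof}
A {\bf cell} is a pair $[J,g]=(J,B_Jg)$ with $J$ spherical and $g\in R$. By Lemma \ref{lem:dir}, $B_Jg\cap R_b\subset R$. Cells are ordered by inclusion in both entries, and distinct comparable cells are called neighbours. The vector $\eta=\eta_J([H^b(gS)])$ depends only on the cell. The {\bf height} of the cell is the pair $(|\eta|,|J|)$. Heights are well ordered lexicographically, by Lemma \ref{lem:harm}(a), and neighbours have different heights.

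We will label each cell by a component of $R_{b-1}$ so that neighbours have equal labels, and so that $[\varnothing,g]$ is labelled by the component of $g$ whenever $g\in R_{b-1}$. This suffices. Indeed, for an edge $g,\sigma_ig$ of $R$ the cell $[\{i\},g]$ contains both $[\varnothing,g]$ and $[\varnothing,\sigma_ig]$, so all labels coincide.

If $\eta=0$, then $H^b(gS)\in\cH_J$, and $\Delta_J^{-1}g\in R_{b-1}$ by Lemma \ref{lem:red}(c). So $B_Jg\cap R_{b-1}$ is non-empty, and it is connected by Lemma \ref{lem:dir}. We label the cell by the component containing it. These labels satisfy both requirements.

Now let $[J,g]$ have $\eta\ne0$, and suppose that all cells of smaller height are labelled as required. We call these cells earlier. It is enough to show that $[J,g]$ has earlier neighbours and that they all carry the same label.

\smallskip
{\it Case 1: the set $D=\{i\mid(\eta,\alpha_i)>0\}$ is non-empty.}
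By Lemma \ref{lem:harm}(b), the cells $[J\cup\{i\},g]$ with $i\in D$ and the cell $[J\cup D,g]$ are earlier. They therefore share one label. An earlier neighbour contained in $[J,g]$ is contained in all of them. An earlier neighbour $[J',g]$ with $J'\supsetneq J$ has $J'\cap D\ne\varnothing$, by the same lemma, so it contains one of them.

\smallskip
{\it Case 2: $\eta$ is antidominant.}
The last two alternatives of Proposition \ref{prop:key} are excluded, by $\eta\ne0$ and by the hypothesis on $R$. So $B_Jg\cap R_b$ has a low element. To a low element $u$ attach the cells
$$[J\setminus N,u],\qquad\varnothing\ne N\subset\{j\in J\mid y_j(u)\le0\}.$$
They are earlier by Lemma \ref{lem:harm}(c). They all contain the one with the largest $N$, so they share a label. Linked elements have an attached cell in common. By Lemma \ref{lem:low}, all attached cells therefore carry the same label.

By Lemma \ref{lem:harm}(b), every earlier neighbour has the form $[J',u]$ with $J'\subsetneq J$ and $u\in B_Jg\cap R_b$. By Lemma \ref{lem:harm}(c) there is $j\in J\setminus J'$ with $y_j(u)\le0$. It remains to see that the cell $[J\setminus\{j\},u]$, which contains $[J',u]$, is attached to a low element. This is clear if $y_j(u)<0$. If $y_j(u)=0$, this cell has the same vector $\eta$. Proposition \ref{prop:key}, applied to $J\setminus\{j\}$, then gives a low element $u'\in B_{J\setminus\{j\}}u$. We have $y_j(u')=0$, so the cell is attached to $u'$.
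\end{proof}

\subsection{Finishing the proof}

\begin{proof}[Proof of Theorem \ref{thm:smc}(b)]
We first show that $R_0$ is connected. For Dynkin $\Gamma$ this is Lemma \ref{lem:dir} with $J=I$. Let $\Gamma$ be non-Dynkin and $g\in R_0$. Then $g$ is joined to $1$ inside some $R_b$ with $b\geq 0$. If $b>0$, the component of $1$ in $R_b$ meets $R_{b-1}$. By Lemma \ref{lem:top} it satisfies the hypothesis of Proposition \ref{prop:morse}. So $g$ is joined to $1$ inside $R_{b-1}$, and we can descend to $b=0$.

Lemma \ref{lem:top} now gives $R_0=B^-$, and $R_{-1}=\varnothing$ if $\Gamma$ is not Dynkin. If $gS\cong S$, then both $g$ and $g^{-1}$ lie in $B^-$. Comparing exponent sums gives $g=1$.

Finally, let $gS\cong S[r]$. If $\Gamma$ is Dynkin, then $\Delta^rgS\cong S$ by Lemma \ref{lem:red}(c), so $g=\Delta^{-r}$. Otherwise $g\in R_{-r}$ and $g^{-1}\in R_r$ force $r=0$, and hence $g=1$.
\end{proof}

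\end{document}
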